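\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\pp}{\mathfrak{p}}

\begin{document}

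\begin{center}
\large Cocompact lattices with few generators and

large injectivity radius.
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Avramidi and Delzant conjectured that their freedom theorem for ideals in group rings extends to symmetric spaces of higher rank. In particular, a group with $N$ generators that acts on a symmetric space of real rank $r$, with displacement large in terms of $N$, should have cohomological dimension at most $r$. We disprove this conjecture.

For all $a,b\geq 2$ we construct closed manifolds covered by the symmetric space of $\SO(a,b)$ whose injectivity radii tend to infinity, while their fundamental groups are generated by $O(ab)$ elements. These groups are congruence subgroups of a single cocompact arithmetic lattice, which is irreducible when $a+b\geq5$. We deduce that the conjecture fails for every symmetric space of non-compact type and rank at least two, with the possible exception of the four spaces of type $A_2$.
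\end{abstract}

\section{Introduction}

\subsection{Number of generators}

In negative curvature, a closed manifold with large injectivity radius has a fundamental group that needs many generators. To be precise, define the \textit{minimal displacement} of an isometric action of a group $\Gamma$ on a space $X$ as the infimum of $d(\gamma x,x)$ over all $x\in X$ and all $\gamma\neq1$. Gromov stated \cite{gromov}, and Kapovich--Weidmann and Arzhantseva proved \cite{kapovich-weidmann,arzhantseva}, that an $N$-generated group acting on a $\delta$-hyperbolic space is free once its minimal displacement is large in terms of $N$ and $\delta$. There is a stronger statement for group rings \cite{ad-rings}. Throughout, ideals are one-sided.

\begin{theorem}[Avramidi--Delzant]\label{thm:ad}
Let $\mathbb{K}$ be a field. If $\Gamma$ acts on a $\delta$-hyperbolic geodesic space with minimal displacement greater than $100\,\delta\log_2((N+1)!)$, then every $N$-generated ideal of $\mathbb{K}[\Gamma]$ is free.
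\end{theorem}

The same authors proposed the following extension to higher rank \cite[Conjecture 4]{ad-waists}.

\begin{conjecture}[Avramidi--Delzant]\label{conj:ad}
Let $X$ be a symmetric space of real rank $r$ with sectional curvature in $[-1,0]$. There is a function $R(N)$ such that, whenever $\Gamma$ acts on $X$ with minimal displacement greater than $R(N)$, every $N$-generated ideal of $\mathbb{K}[\Gamma]$ has a free resolution of length $r-1$.
\end{conjecture}

For the augmentation ideal, this says that such a group has cohomological dimension at most $r$ if it is generated by $N$ elements. That special case is left open in \cite{ad-waists} already for $\Hy^2\times\Hy^2$. For $X$ of non-compact type, it would force the number of generators of a cocompact lattice to tend to infinity with the injectivity radius of the quotient. Our main result is that this does not happen.

Let $X_{a,b}$ be the symmetric space of $\SO(a,b)$, normalized as in Section \ref{sec:notation}. It has dimension $ab$ and real rank $\min\{a,b\}$.

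\begin{theorem}\label{thm:main}
There is a universal constant $C$ with the following property. For all $a,b\geq2$ there is a torsion-free cocompact arithmetic lattice $\Gamma\leq\Spin(a,b)$, and for each prime $p\equiv1\pmod 8$ a congruence subgroup $\Delta_p\leq\Gamma$, such that:
\begin{enumerate}
\item $\Delta_p$ is generated by at most $C(a-1)(b-1)$ elements.
\item The closed manifold $M_p:=\Delta_p\backslash X_{a,b}$ satisfies
\[ \inj(M_p)\geq\frac{\log p}{2(a+b)}-\frac{\log 2}{2}. \]
\end{enumerate}
\end{theorem}

For $a=b=2$ the space is $\Hy^2\times\Hy^2$. In all other cases the Lie group is simple, so the lattices are irreducible. The symmetric spaces of $\mathrm{Sp}_4(\R)$, $\SL_4(\R)$ and $\mathrm{SU}(2,2)$ are among these.

The closest earlier result we know concerns lattices that are not cocompact \cite{sharma-venkataramana}.

\begin{theorem}[Sharma--Venkataramana]\label{thm:sv}
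Every non-cocompact arithmetic lattice in a simple Lie group of real rank at least two has a finite index subgroup generated by three elements.
\end{theorem}

For finite index subgroups of $\SL_n(\Z)$, $n\geq3$, Meiri lowered three to two, answering a question of Lubotzky \cite{meiri}. Both proofs rely on unipotent elements. These have minimal displacement zero, so the results say nothing about Conjecture \ref{conj:ad}.

For cocompact lattices, the general upper bounds on the number of generators are in terms of the covolume. There is a linear bound due to Gelander \cite{gelander}. In higher rank there are sublinear bounds, due to Ab\'ert--Gelander--Nikolov \cite{agn} for subgroups of right-angled lattices and to Fr\k{a}czyk--Mellick--Wilkens \cite{fmw} in general. Theorem \ref{thm:main} gives a constant bound, but only along the particular sequences we construct.

\subsection{Ideals, cohomological dimension, and cells}

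The groups $\Delta_p$ have cohomological dimension $ab$, which is as large as possible. Using totally geodesic subspaces, we can also treat almost all other symmetric spaces.

\begin{corollary}\label{cor:all}
Let $X$ be a symmetric space of non-compact type and real rank $r\geq2$ whose restricted root system is not of type $A_2$. For every $R>0$ there is a group generated by at most $C+r-2$ elements that acts on $X$ with minimal displacement greater than $R$ and has cohomological dimension $r+2$ over every field. Its augmentation ideal has projective dimension $r+1$. Hence Conjecture \ref{conj:ad} is false for $X$.
\end{corollary}

In rank one the conjecture holds by Theorem \ref{thm:ad}. Thus, among spaces of non-compact type, only four remain undecided (see Problem \ref{problem:a2}).

Conjecture \ref{conj:ad} was motivated by cellular waist inequalities. As explained in \cite{ad-waists}, it would imply the following for a closed $d$-manifold $M$ covered by $X$ and $0<k<d-m-(r-1)$. If $\inj(M)$ is large, then every PL map $M\to\R^m$ has a fiber all of whose cell structures have many $k$-cells. For $k=1$ this consequence is false as well, already for constant maps.

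\begin{corollary}\label{cor:cells}
Let $a,b\geq2$ with $a+b\geq5$. Each manifold $M_p$ of Theorem \ref{thm:main} has a Morse function with one critical point of index $0$ and at most $C(a-1)(b-1)$ critical points of index $1$. It has a cell structure with the same bounds on the numbers of $0$-cells and $1$-cells.
\end{corollary}

\subsection{Outline}

Section \ref{sec:examples} gives a short counterexample for $\Hy^2\times\Hy^2$ and lists the questions we leave open.

Section \ref{sec:prelim} fixes notation and collects what we need about fiber products and quadratic forms.

Section \ref{sec:generation} shows that congruence subgroups of a few copies of $\Spin(2,2)$ always generate a congruence subgroup of $\Spin(a,b)$, whatever their levels.

Section \ref{sec:twist} contains the proofs of Theorem \ref{thm:main} and Corollaries \ref{cor:all} and \ref{cor:cells}. We define a subgroup of large displacement by matching the reductions modulo two conjugate primes. The matching is chosen so that this subgroup meets each copy of $\Spin(2,2)$ in a fiber product over a finite group with few relators.

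\section{Examples and further problems}\label{sec:examples}

\subsection{Products of two surfaces}

The example below displays two of the three ingredients of the proof. A finite group with few relators gives a fiber product with few generators, and Galois conjugation rules out short elements.

\begin{example}\label{example:product}
Let $\DD$ be the quaternion order over $\Z[\sqrt2]$ generated by anticommuting elements with squares $-1$ and $\sqrt2-1$. Its elements of reduced norm $1$ that are congruent to $1$ modulo $3$ form a closed surface group $\Lambda\leq\SL_2(\R)$. A prime $p\equiv1\pmod8$ splits as $\pp\pp'$, and by strong approximation the two reductions are surjections $\varphi,\varphi':\Lambda\to\SL_2(\Fp)$. Set
\[ P_p:=\{(x,y)\in\Lambda\times\Lambda \mid \varphi(x)=\varphi'(y)\}. \]
Then:
\begin{enumerate}
\item The number of generators of $P_p$ is bounded independently of $p$.\label{item:e1}
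\item The minimal displacement of $P_p$ on $\Hy^2\times\Hy^2$ tends to infinity with $p$.\label{item:e2}
\item The number of relators needed to present $P_p$ tends to infinity with $p$.\label{item:e3}
\end{enumerate}
\end{example}

\begin{proof}
\ref{item:e1}: Combine Lemma \ref{lem:fiber} and Theorem \ref{thm:cr} below.

\ref{item:e2}: Give $\Hy^2$ curvature $-1$ and denote Galois conjugation by a bar. The conjugate quaternion algebra is definite, so $|\overline{\tr x}|\leq2$ for all $x\in\Lambda$. Suppose $(x,y)\in P_p$ moves some point by at most $R$. Then $|\tr x|$ and $|\tr y|$ are at most $2\cosh(R/2)$. The number $\tr x-\overline{\tr y}$ lies in $\pp$, and its norm has absolute value at most $(2\cosh(R/2)+2)^2$. For large $p$ it therefore vanishes, which gives $|\tr x|,|\tr y|\leq2$. Non-trivial elements of $\Lambda$ are hyperbolic, so $x=y=1$.

\ref{item:e3}: The Euler characteristic $2-2b_1+b_2$ of $P_p$ equals $|\SL_2(\Fp)|\cdot\chi(\Lambda)^2$, and every presentation has at least $b_2$ relators.
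\end{proof}

\subsection{Remaining cases}

Our construction starts from two commuting copies of $\SL_2(\R)$. These do not exist in type $A_2$, that is, in $\SL_3$ over the reals, the complex numbers or the quaternions, and in $E_{6(-26)}$.

\begin{problem}\label{problem:a2}
Does Conjecture \ref{conj:ad} hold for the four symmetric spaces of type $A_2$?
\end{problem}

We cannot place our subgroups inside a prescribed subgroup of finite index. So the following cocompact version of Theorem \ref{thm:sv} is not settled here.

\begin{problem}
Let $\Gamma$ be as in Theorem \ref{thm:main}, with $a+b\geq5$. Is there an $N$ such that every finite index subgroup of $\Gamma$ contains an $N$-generated subgroup of finite index?
\end{problem}

The last item of Example \ref{example:product} leaves room for a weaker form of the conjecture.

\begin{problem}
Suppose a group with $N$ generators and $N$ relators acts on a symmetric space of real rank $r$, with minimal displacement large in terms of $N$. Is its cohomological dimension at most $r$?
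\end{problem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}\label{sec:notation}

Let $F=\mathbb{Q}(\sqrt2)$ and $\OO=\Z[\sqrt2]$. Let $\sigma_1,\sigma_2:F\to\R$ be the embeddings sending $\sqrt2$ to $\sqrt2$ and to $-\sqrt2$. The letters $v,w$ denote finite places of $F$, and as subscripts they denote completions. A place is \textit{odd} if it does not divide $2$. We write $\A$ for the ring of finite adeles of $F$.

The unit $\epsilon:=1-\sqrt2$ has norm $-1$, and $\sigma_1(\epsilon)<0<\sigma_2(\epsilon)$. Fix $a,b\geq2$, set $n=a+b$, and equip $V=F^n$ with the quadratic form
\[ q(x)=x_1^2+\dots+x_a^2+\epsilon\,(x_{a+1}^2+\dots+x_n^2). \]
The associated bilinear form is normalized by $\langle x,x\rangle=q(x)$. We call the indices $1,\dots,a$ \textit{positive} and the others \textit{negative}.

At $\sigma_2$ the form is positive definite. Hence $q(x)\neq0$ for all non-zero $x\in V$, and every subspace of $V$ is non-degenerate. At $\sigma_1$ the form has signature $(a,b)$. A subspace is called \textit{indefinite} if it is so at $\sigma_1$.

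For $I\subset\{1,\dots,n\}$, let $V_I$ and $L_I$ be the spans of the basis vectors $e_i$, $i\in I$, over $F$ and over $\OO$. At odd places, $L_{I,v}$ is unimodular. A vector of $L_{I,v}$ is \textit{primitive} if it is non-zero modulo $v$.

We regard the points of $X_{a,b}$ as Euclidean norms on $\R^n$. The metric is normalized by $d(gx,x)^2=\sum_i(\log s_i)^2$, where the $s_i$ are the singular values of $g\in\SO(a,b)$ with respect to $x$. If $\rho(g)$ is the spectral radius of $g$, then
\begin{equation}\label{eq:radius}
d(gx,x)\geq\log\rho(g)\quad\text{for all }x\in X_{a,b}.
\end{equation}
Any other invariant Riemannian metric changes distances by a bounded factor, so the normalization plays no role in Conjecture \ref{conj:ad}.

\subsection{Fiber products}

The next lemma is the usual finite generation argument for fiber products \cite{mihailova,bbms}, with the generators counted. The count does not depend on the lengths of the relators.

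\begin{lemma}\label{lem:fiber}
Let $\Lambda_+$ and $\Lambda_-$ be groups generated by $d$ elements each. Let $\varphi_\pm:\Lambda_\pm\to Q$ be surjections onto a group that has a finite presentation with $m$ relators. Then
\[ P:=\{(x,y)\in\Lambda_+\times\Lambda_- \mid \varphi_+(x)=\varphi_-(y)\} \]
is generated by $3d+m$ elements.
\end{lemma}

\begin{proof}
Lift the generators of the presentation to a tuple $\lambda$ in $\Lambda_-$, and let $r_1,\dots,r_m$ be the relators. For each of the $d$ generators $y_j$ of $\Lambda_-$, choose a word $u_j$ with $\varphi_-(y_j)=\varphi_-(u_j(\lambda))$. The $m+d$ elements $r_i(\lambda)$ and $y_j^{-1}u_j(\lambda)$ lie in $\ker\varphi_-$. The quotient of $\Lambda_-$ by their normal closure is generated by $\lambda$, which satisfies the relators there. So this quotient is $Q$, and these elements normally generate $\ker\varphi_-$.

Both projections $P\to\Lambda_\pm$ are onto. Choose $2d$ elements of $P$ generating a subgroup that surjects onto both factors. Let $P'$ be generated by them and by the pairs $(1,y)$, where $y$ ranges over the $m+d$ elements above. Since $P'$ surjects onto $\Lambda_-$, it contains $1\times\ker\varphi_-$. This is the kernel of $P\to\Lambda_+$, and $P'$ surjects onto $\Lambda_+$, so $P'=P$.
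\end{proof}

We will apply the lemma together with the following result \cite{campbell-robertson}.

\begin{theorem}[Campbell--Robertson]\label{thm:cr}
For every odd prime $p$, the group $\SL_2(\Fp)$ has a presentation with two generators and two relators.
\end{theorem}

Adding four commutators, we see that $\SL_2(\Fp)\times\SL_2(\Fp)$ has a presentation with eight relators.

\subsection{Spin groups}\label{sec:spin}

The material in this section is standard, and can be found in \cite{omeara,platonov-rapinchuk}.

Let $\Cl$ be the Clifford algebra of $(\OO^n,q)$. It is the $\OO$-algebra generated by anticommuting elements $e_1,\dots,e_n$ with $e_i^2=q(e_i)$. Let $g\mapsto g^*$ be the anti-automorphism that fixes each $e_i$. The algebraic group $G=\Spin(V)$ consists of the even elements $g$ with $gg^*=1$ that normalize $V$. Conjugation defines $\pi:G\to\SO(V)$, and for a vector $x$ we write $g\cdot x$ for $\pi(g)x$.

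For a subspace $W\leq V$, the group $\Spin(W)$ is the subgroup of $G$ fixing $W^\perp$ pointwise. We put $G_I:=\Spin(V_I)$. Over any field containing $F$, the map $\Spin(W)\to\SO(W)$ has kernel $\{\pm1\}$. Its image is the kernel of the \textit{spinor norm} $\sn$, the homomorphism that sends the product of the reflections along $x_1,\dots,x_k$ to $q(x_1)\cdots q(x_k)$ modulo squares.

By the implicit function theorem, $\Spin(W)(F_v)\to\SO(W_v)$ is an open map. For the same reason, if $\dim W\geq2$, an open subgroup of $\Spin(W)(F_v)$ has open orbits on each sphere $\{x\in W_v\mid q(x)=c\}$ with $c\neq0$.

A \textit{congruence subgroup} of $G_I$ is a subgroup of $G_I(F)$ that contains $G_I(F)\cap K$ with finite index, for some compact open subgroup $K\leq G_I(\A)$. The identity of $G_I(\A)$ has a neighborhood basis consisting of compact open subgroups $\prod_vK_v$ in which almost every $K_v$ is the full stabilizer of $L_{I,v}$.

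The following two facts are \cite[101:8]{omeara} and a case of strong approximation \cite[Theorem 7.12]{platonov-rapinchuk}.

\begin{theorem}[Eichler, Kneser]\label{thm:sa}
Let $W\leq V$ be an indefinite subspace of dimension at least $3$. Then:
\begin{enumerate}
\item The spinor norms of elements of $\SO(W)(F)$ are exactly the classes of the $\lambda\in F$ with $\sigma_2(\lambda)>0$.
\item $\Spin(W)(F)$ is dense in $\Spin(W)(\A)$.
\end{enumerate}
\end{theorem}

\subsection{Orbits of vectors}

The three lemmas of this section are classical in substance. We prove them in the exact forms we need.

\begin{lemma}\label{lem:local}
Let $v$ be an odd place, $|I|\geq3$, and $c\in\OO_v$. The primitive vectors $z\in L_{I,v}$ with $q(z)=c$ form a single non-empty orbit of $\SO(L_{I,v})$. If $|I|\geq4$, they form a single orbit of the stabilizer of $L_{I,v}$ in $G_I(F_v)$.
\end{lemma}

\begin{proof}
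Write $L=L_{I,v}$ and let $z\in L$ be any primitive vector. The reduction of $L$ is a non-degenerate space of dimension at least $3$ over a finite field, so it is spanned by isotropic vectors. One of them pairs non-trivially with $z$. By Hensel's lemma we obtain $f'\in L$ with $q(f')=0$ and $\langle z,f'\rangle=1$. Set $f=z-\frac12q(z)f'$. Then $q(f)=0$, $\langle f,f'\rangle=1$, and
\[ z=f+\tfrac12q(z)f',\qquad L=(\OO_vf+\OO_vf')\perp L'. \]
In particular $f+\frac12cf'$ is a primitive vector on which $q$ equals $c$.

The lattice $L'$ is unimodular, and its rank and determinant class do not depend on $z$. These determine it up to isometry \cite[92:1a]{omeara}. Hence the orthogonal group of $L$ is transitive on the primitive vectors with a given value of $q$. Isometries of $L'$ fix $z$, so a reflection of $L'$ can be used to correct the determinant.

Finally, the spinor norms of the rotations of a unimodular lattice of rank at least $2$ are exactly the classes of units \cite[92:5]{omeara}. If $|I|\geq4$, this applies to both $L$ and $L'$, so a rotation of $L'$ can be used to correct the spinor norm.
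\end{proof}

\begin{lemma}\label{lem:witt}
Let $I$ contain at least two positive and at least two negative indices, and let $K\leq G_I(\A)$ be a compact open subgroup. If $x,y\in V_I$ are non-zero and $y\in K\cdot x$, then $y=\gamma\cdot x$ for some $\gamma\in G_I(F)\cap K$.
\end{lemma}

\begin{proof}
The space $W=V_I\cap x^\perp$ is indefinite of dimension at least $3$. Since $q(x)=q(y)$, Witt's theorem gives an isometry of $V_I$ taking $x$ to $y$. By the first part of Theorem \ref{thm:sa}, we can correct its determinant and spinor norm with an isometry of $W$. So $y=\gamma_0\cdot x$ for some $\gamma_0\in G_I(F)$.

The stabilizer of $x$ in $G_I$ is $\Spin(W)$. Hence the hypothesis says that the open subset $\gamma_0^{-1}K\cap\Spin(W)(\A)$ of $\Spin(W)(\A)$ is non-empty. By the second part of Theorem \ref{thm:sa} it contains a rational point $s$. Take $\gamma=\gamma_0s$.
\end{proof}

For ternary forms the local--global principle for integral representations has exceptions. They disappear if the number represented has odd valuation at a good place. This goes back to Jones--Watson and Kneser \cite{jones-watson,kneser-ternary}.

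\begin{lemma}\label{lem:ternary}
Let $|J|=3$ with $V_J$ indefinite, and let $K'=\prod_vK'_v$ be a compact open subgroup of $\SO(V_J)(\A)$. Let $c\in F$ satisfy $\sigma_2(c)>0$, and assume that $c$ has odd valuation at some odd place $w$ with $K'_w=\SO(L_{J,w})$. Suppose we are given vectors $x_v\in V_{J,v}$ with $q(x_v)=c$ for all $v$, and with $x_v\in L_{J,v}$ for almost all $v$. Then there is $x\in V_J$ with $x\in K'_vx_v$ for all $v$.
\end{lemma}

\begin{proof}
The number $c$ is represented by $V_J$ at every place, including $\sigma_1$ and $\sigma_2$. By the Hasse--Minkowski theorem there is $x_0\in V_J$ with $q(x_0)=c$. Witt's theorem gives $g_v\in\SO(V_{J,v})$ with $g_vx_0=x_v$. For almost all $v$ both vectors are primitive, and Lemma \ref{lem:local} lets us take $g_v\in\SO(L_{J,v})$. Thus $g=(g_v)$ lies in $\SO(V_J)(\A)$, and $\sn(g)$ is represented by a finite idele $\xi$.

Let $W=V_J\cap x_0^\perp$ and $E=F(\sqrt{-\det W})$. Modulo squares, $\det W$ is $c$ times a unit of $\OO$. So $E$ is a quadratic extension that is ramified at $w$, and it is complex at $\sigma_2$. The plane $W$ is similar to $E$ with its norm form, and multiplication by $\eta/\bar\eta$ is a rotation of spinor norm $N_{E/F}(\eta)$. Therefore the norm of every finite idele of $E$ is the spinor norm of an element of $\SO(W)(\A)$.

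The principal ideles and the norms from $E$ generate a subgroup of index $2$ in the full idele group of $F$ \cite[65:21]{omeara}. A non-square unit at $w$ is not a local norm, so by Hilbert reciprocity it lies outside this subgroup. Extending $\xi$ by $1$ at the real places, we can thus write
\[ \xi=\mu\cdot\lambda\cdot N_{E/F}(\eta), \]
with $\mu\in\OO_w^\times$, $\lambda\in F^\times$, and $\eta$ an idele of $E$. Since $E$ is complex at $\sigma_2$, we have $\sigma_2(\lambda)>0$. Now choose $\kappa\in K'_w$, $\gamma\in\SO(V_J)(F)$ and $s\in\SO(W)(\A)$ whose spinor norms are these three factors at all finite places. For $\kappa$ we use \cite[92:5]{omeara}, and for $\gamma$ we use Theorem \ref{thm:sa}.

The element $\kappa^{-1}gs^{-1}\gamma^{-1}$ has trivial spinor norm at all finite places, so it lifts to $G_J(\A)$. By Theorem \ref{thm:sa} it equals $\kappa_1\gamma_1$ for some $\kappa_1\in K'$ and $\gamma_1\in\SO(V_J)(F)$. Set $x=\gamma_1\gamma x_0$. Then $\kappa\kappa_1x=gs^{-1}x_0=(x_v)_v$, as required.
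\end{proof}

\section{Generating congruence subgroups}\label{sec:generation}

Call a set $I\subset\{1,\dots,n\}$ \textit{admissible} if it contains $1$ and $n$, at least two positive indices, and at least two negative indices. There are $(a-1)(b-1)$ admissible sets with four elements.

\begin{proposition}\label{prop:generation}
Let $\Delta\leq G(F)$ be a subgroup that contains a congruence subgroup of $G_I$ for each admissible $I$ with $|I|=4$. Then $\Delta$ contains a congruence subgroup of $G$.
\end{proposition}

The proof factors elements of a spin group through stabilizers of vectors. This method comes from Kneser's work on the congruence subgroup problem \cite{kneser-spin}, and Erovenko and Rapinchuk used it to prove bounded generation for isotropic forms \cite{erovenko-rapinchuk}.

\begin{proof}[Proof of Proposition \ref{prop:generation}:]
We show by induction on $|I|$ that $\Delta$ contains a congruence subgroup of $G_I$ for every admissible $I$.

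Let $|I|\geq5$. Then $I$ has three indices of the same sign, so it has two such indices $i,j$ outside $\{1,n\}$. Both $I\setminus\{i\}$ and $I\setminus\{j\}$ are admissible. Set
\[ u:=e_i,\qquad A:=G_{I\setminus\{i\}},\qquad B:=G_{I\setminus\{j\}}, \]
so that $A$ is the stabilizer of $u$ in $G_I$. Fix a three-element set $J$ with $\{1,n\}\subset J\subset I\setminus\{i,j\}$. Then $V_J$ is indefinite and $G_J\leq A\cap B$.

By the induction hypothesis, there is a compact open subgroup $K=\prod_vK_v$ of $G_I(\A)$ with
\begin{equation}\label{eq:AB}
A(F)\cap K\subset\Delta,\qquad B(F)\cap K\subset\Delta.
\end{equation}
Let $T$ be a finite set of places such that each $v\notin T$ is odd and has $K_v$ equal to the stabilizer of $L_{I,v}$. Put $A_v=K_v\cap A(F_v)$ and $B_v=K_v\cap B(F_v)$, and define
\[ K'_v:=\begin{cases}\pi(K_v\cap G_J(F_v))&\text{if }v\in T,\\ \SO(L_{J,v})&\text{if }v\notin T.\end{cases} \]
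The product of the $K'_v$ is a compact open subgroup of $\SO(V_J)(\A)$.

For $g\in K_v$, write $g\cdot u=tu+y$ with $y\perp u$. Then
\begin{equation}\label{eq:qy}
q(y)=(1-t^2)\,q(u).
\end{equation}
We say that $g$ is \textit{good} if there is $x_v\in V_{J,v}$ such that every $x\in K'_vx_v$ satisfies
\begin{equation}\label{eq:good}
tu+x\in B_v\cdot u\qquad\text{and}\qquad y\in A_v\cdot x.
\end{equation}

\begin{center}
Claim 1: If $v\notin T$, then every $g\in K_v$ is good, with $x_v\in L_{J,v}$.
\end{center}

Here $t$ and $y$ are integral. Write $y=sz$ with $s\in\OO_v$ and $z\in L_{I\setminus\{i\},v}$ primitive. By Lemma \ref{lem:local} there is a primitive $z_0\in L_{J,v}$ with $q(z_0)=q(z)$. Set $x_v=sz_0$.

Any $x\in K'_vx_v$ has the form $sz_1$, with $z_1\in L_{J,v}$ primitive and $q(z_1)=q(z)$. Lemma \ref{lem:local} for $I\setminus\{i\}$ gives $z\in A_v\cdot z_1$, so $y\in A_v\cdot x$. The vector $tu+x$ lies in $L_{I\setminus\{j\},v}$, and $q(tu+x)=q(u)$ by (\ref{eq:qy}). This is a unit, so $tu+x$ is primitive. Lemma \ref{lem:local} for $I\setminus\{j\}$ now gives $tu+x\in B_v\cdot u$.

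\begin{center}
Claim 2: If $v\in T$, then $K_v$ has a non-empty open

subset $U_v$ consisting of good elements.
\end{center}

The group $K_v\cap G_J(F_v)$ fixes $u$ and lies in $A_v\cap B_v$. So it is enough to check (\ref{eq:good}) for $x=x_v$.

Choose $\xi\in V_{J,v}$ close to $0$ with $q(\xi)\neq0$, and let $t_1$ be the square root of $1-q(\xi)/q(u)$ that is close to $1$. The vector $u_1=t_1u+\xi$ is close to $u$ on the sphere $\{q=q(u)\}$ of $V_{I\setminus\{j\},v}$. The orbit $B_v\cdot u$ is open in this sphere, so we may assume that it contains $u_1$.

Suppose $g\cdot u=tu+y$ is close to $u_1$. Let $s$ be the square root of $q(y)/q(\xi)$ that is close to $1$, and set $x_v=s\xi$. Then $tu+x_v$ lies on the same sphere and is close to $u_1$, so it belongs to $B_v\cdot u$. The vector $s^{-1}y$ is close to $\xi$ on the sphere $\{q=q(\xi)\}$ of $V_{I\setminus\{i\},v}$, so it belongs to the open orbit $A_v\cdot\xi$. Hence $y\in A_v\cdot x_v$.

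Thus every $g\in K_v$ that takes $u$ into a small enough open neighborhood of $u_1$ is good. These elements form an open set, which is non-empty because $u_1\in K_v\cdot u$. This proves the claim.

\medskip

Now fix a place $w\notin T$. Let $U_w$ be the open set of those $g\in K_w$ for which $q(y)$ has valuation exactly $1$. To see that it is non-empty, let $t-1$ be a uniformizer. By Lemma \ref{lem:local} there is $y\in L_{J,w}$ satisfying (\ref{eq:qy}), and by the same lemma $tu+y\in K_w\cdot u$. Set
\[ U:=\prod_{v\in T\cup\{w\}}U_v\ \times\prod_{v\notin T\cup\{w\}}K_v. \]
This is a non-empty open subset of $K$.

\begin{center}
Claim 3: $G_I(F)\cap U\subset\Delta$.
\end{center}

Let $g\in G_I(F)\cap U$ and write $g\cdot u=tu+y$, where now $t$ and $y$ are rational over $F$. The number $c=q(y)$ has valuation $1$ at $w$. In particular $y\neq0$, so $\sigma_2(c)>0$.

Claims 1 and 2 provide a vector $x_v$ at every place, integral outside $T$, and $q(x_v)=c$ by (\ref{eq:good}). By Lemma \ref{lem:ternary} there is a single $x\in V_J$ that satisfies (\ref{eq:good}) at all places. Applying Lemma \ref{lem:witt} twice, we find $\beta\in B(F)\cap K$ and $\alpha\in A(F)\cap K$ with
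\[ \beta\cdot u=tu+x,\qquad \alpha\cdot x=y. \]
Since $\alpha$ fixes $u$, we get $\alpha\beta\cdot u=g\cdot u$. So $(\alpha\beta)^{-1}g$ lies in $A(F)\cap K$, and $g\in\Delta$ by (\ref{eq:AB}). This proves the claim.

\medskip

By Theorem \ref{thm:sa} there is some $g_0\in G_I(F)\cap U$. Choose a compact open subgroup $K''$ with $g_0K''\subset U$. For $\gamma\in G_I(F)\cap K''$, Claim 3 shows that both $g_0$ and $g_0\gamma$ lie in $\Delta$. Hence $G_I(F)\cap K''\subset\Delta$, which completes the induction.
\end{proof}

\section{Twisted diagonal subgroups}\label{sec:twist}

We now prove Theorem \ref{thm:main} and its two corollaries. Set
\[ \Gamma:=G(F)\cap(1+3\,\Cl). \]
This is a congruence subgroup of $G$. It acts faithfully on the free abelian group $\Cl$ by left multiplication, and the action is trivial modulo $3$. By Minkowski's lemma, $\Gamma$ is torsion-free. Since $q$ is anisotropic over $F$ and definite at $\sigma_2$, the embedding $\sigma_1$ realizes $\Gamma$ as a cocompact lattice in $\Spin(a,b)$ \cite[Theorem 4.12]{platonov-rapinchuk}.

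Let $p\equiv1\pmod8$ be a prime. Then $2$ is a square modulo $p$, so $p\OO=\pp\pp'$ with $\OO/\pp=\OO/\pp'=\Fp$. We denote the two reductions of an element $x$ by $x_{\pp}$ and $x_{\pp'}$. The product $\epsilon_{\pp}\epsilon_{\pp'}=-1$ is also a square in $\Fp$, so there is $\ell\in\Fp$ with $\ell^2\epsilon_{\pp'}=\epsilon_{\pp}$. The formulas
\begin{equation}\label{eq:theta}
\theta(e_1)=-e_1,\qquad \theta(e_i)=e_i\ \ (1<i\leq a),\qquad \theta(e_i)=\ell e_i\ \ (i>a)
\end{equation}
define an isometry between the two reductions of $(\OO^n,q)$. It extends to an isomorphism of $\Fp$-algebras $\theta:\Cl/\pp\Cl\to\Cl/\pp'\Cl$ that commutes with $*$. Define
\[ H_p:=\{\gamma\in\Gamma\mid\theta(\gamma_{\pp})=\gamma_{\pp'}\}. \]

The next lemma is a variant of the trace estimate used by Buser and Sarnak for principal congruence subgroups \cite{buser-sarnak}.

\begin{lemma}\label{lem:displacement}
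The minimal displacement of $H_p$ on $X_{a,b}$ is at least $\frac1n\log p-\log2$.
\end{lemma}

\begin{proof}
Let $\gamma\in H_p$ be non-trivial, and let $\chi\in\OO[t]$ be the characteristic polynomial of $\pi(\gamma)$. The two reductions of $\pi(\gamma)$ are conjugate by $\theta$, so the two reductions of $\chi$ agree. Hence every coefficient $x+y\sqrt2$ of $\chi$, with $x,y\in\Z$, satisfies $p\mid y$.

The matrix $\sigma_2(\pi(\gamma))$ lies in a compact group. So it is diagonalizable over $\mathbb{C}$, with eigenvalues on the unit circle. If $\chi$ had coefficients in $\Z$, these eigenvalues would be roots of unity by Kronecker's theorem. Then $\gamma$ would have finite order, which is impossible in $\Gamma$.

So some coefficient $c=x+y\sqrt2$ has $|y|\geq p$. Let $\rho\geq1$ be the spectral radius of $\sigma_1(\pi(\gamma))$. Then
\[ 2\sqrt2\,p\leq|\sigma_1(c)-\sigma_2(c)|\leq2^n\rho^n+2^n\leq2\,(2\rho)^n. \]
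Thus $\rho\geq\frac12p^{1/n}$, and the lemma follows from (\ref{eq:radius}).
\end{proof}

The minus sign in (\ref{eq:theta}) is needed only for the following lemma. It makes $\theta$ exchange the two simple factors of each $G_I$, and this is what produces a fiber product.

\begin{lemma}\label{lem:few}
There is a universal constant $C$ such that, for every admissible $I$ with $|I|=4$, the group $H_p$ contains a congruence subgroup of $G_I$ generated by at most $C$ elements.
\end{lemma}

\begin{proof}
Write $I=\{1,j,k,n\}$ with $j$ positive and $k$ negative. Let $\Cl_I^0$ be the even part of the subalgebra of $\Cl$ generated by $e_1,e_j,e_k,e_n$. The element
\[ z:=\epsilon^{-1}e_1e_je_ke_n \]
is central in $\Cl^0_I$ and satisfies $z^2=1$ and $z^*=z$. The elements $e_1e_j$ and $e_1e_k$ anticommute and have squares $-1$ and $-\epsilon$. They generate a quaternion order $\DD$, and $\Cl_I^0=\DD\oplus z\DD$. The algebra $D=\DD\otimes F$ is split at $\sigma_1$, and $\DD_v\cong M_2(\OO_v)$ at every odd place.

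The idempotents $\frac12(1\pm z)$ identify $\Cl_I^0\otimes F$ with $D\times D$, in such a way that $*$ is quaternion conjugation on each factor. This gives the usual decomposition
\[ G_I=G_+\times G_-,\qquad G_\pm\cong\SL_1(D). \]
The same decomposition holds over $\OO_v$ for odd $v$, and hence modulo $\pp$ and $\pp'$. We write $S_\pm$ and $S'_\pm$ for the factors modulo $\pp$ and modulo $\pp'$, respectively. All four are isomorphic to $\SL_2(\Fp)$.

Set $\Lambda_\pm:=\Gamma\cap G_\pm(F)$. These are arithmetic groups, so they are finitely generated. Up to isomorphism they do not depend on $I$, $a$, $b$ or $p$, so each is generated by $d$ elements for a universal $d$. Their product is a congruence subgroup of $G_I$. As $p\neq2,3$, Theorem \ref{thm:sa} shows that the reduction maps
\begin{equation}\label{eq:onto}
\Lambda_+\to S_+\times S'_+,\qquad \Lambda_-\to S_-\times S'_-
\end{equation}
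are surjective.

By (\ref{eq:theta}) and the choice of $\ell$,
\[ \theta(z_{\pp})=-\epsilon_{\pp}^{-1}\ell^2\,e_1e_je_ke_n=-z_{\pp'}. \]
Therefore $\theta$ maps $S_+$ onto $S'_-$ and $S_-$ onto $S'_+$. Let $Q=S'_+\times S'_-$, and define $\varphi_\pm:\Lambda_\pm\to Q$ by
\[ \varphi_+(x)=\big(x_{\pp'},\,\theta(x_{\pp})\big),\qquad \varphi_-(y)=\big(\theta(y_{\pp}),\,y_{\pp'}\big). \]
Both maps are surjective by (\ref{eq:onto}).

For $x\in\Lambda_+$ and $y\in\Lambda_-$, the product $xy$ lies in $H_p$ if and only if $\theta(x_{\pp})\theta(y_{\pp})=x_{\pp'}y_{\pp'}$. Comparing components in $S'_+\times S'_-$, this is the condition $\varphi_+(x)=\varphi_-(y)$. So $H_p\cap(\Lambda_+\times\Lambda_-)$ is the fiber product of $\varphi_+$ and $\varphi_-$.

By Lemma \ref{lem:fiber} and Theorem \ref{thm:cr}, this group is generated by $C:=3d+8$ elements. It contains all elements of $\Lambda_+\times\Lambda_-$ that are trivial modulo $p$, so it is a congruence subgroup of $G_I$.
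\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}:]
Let $\Delta_p\leq H_p$ be generated by the $(a-1)(b-1)$ subgroups given by Lemma \ref{lem:few}. It is generated by at most $C(a-1)(b-1)$ elements. By Proposition \ref{prop:generation} it contains a congruence subgroup of $G$, so it has finite index in $\Gamma$ and $M_p$ is a closed manifold. In non-positive curvature the injectivity radius is half the minimal displacement of the deck group, so Lemma \ref{lem:displacement} gives the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}:]
Let $\mathfrak{g}$ be the Lie algebra of the isometry group of $X$. Let $\vartheta$ be the Cartan involution at a point $o\in X$, and $\mathfrak{a}$ a maximal abelian subspace of its $(-1)$-eigenspace.

There are orthogonal restricted roots $\alpha,\beta$ such that neither $\alpha+\beta$ nor $\alpha-\beta$ is a root. Indeed, if the Dynkin diagram has two non-adjacent nodes, take the corresponding simple roots. Otherwise the root system has type $B_2$, $BC_2$ or $G_2$. In these cases take a root $\alpha$ of maximal length and a root $\beta$ orthogonal to it.

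A non-zero vector of the root space $\mathfrak{g}_\alpha$ and its image under $\vartheta$ generate a $\vartheta$-stable copy of $\mathfrak{sl}_2(\R)$ \cite[Proposition 6.52]{knapp}, and the same holds for $\beta$. These two subalgebras commute with each other and with $\ker\alpha\cap\ker\beta\subset\mathfrak{a}$. The identity component of the isometry group is linear, so we obtain an isometric action of $\SL_2(\R)\times\SL_2(\R)\times\R^{r-2}$ on $X$. The orbit $Y$ of $o$ is a complete totally geodesic submanifold. Up to rescaling the factors, it is equivariantly isometric to $\Hy^2\times\Hy^2\times\R^{r-2}$.

Take $\Delta_p\leq\Spin(2,2)=\SL_2(\R)\times\SL_2(\R)$ from Theorem \ref{thm:main}, and set $\Gamma_p=\Delta_p\times(p\Z)^{r-2}$. This group is generated by at most $C+r-2$ elements, and its minimal displacement on $Y$ tends to infinity with $p$. The nearest point projection $X\to Y$ is equivariant and $1$-Lipschitz, so the minimal displacement on $X$ is the same.

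The quotient $\Gamma_p\backslash Y$ is a closed orientable aspherical manifold of dimension $r+2$. Hence, for every field $\mathbb{K}$, the trivial $\mathbb{K}[\Gamma_p]$-module has projective dimension $r+2$, and the augmentation ideal has projective dimension $r+1$. This ideal is generated by the elements $\gamma-1$ with $\gamma$ in a generating set, and it has no free resolution of length $r-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cells}:]
Here $\dim M_p=ab\geq6$. Represent the generators of $\Delta_p$ by an embedded wedge of circles, and let $Z$ be a regular neighborhood of it. Then $Z$ consists of one $0$-handle and at most $C(a-1)(b-1)$ handles of index $1$.

Let $W$ be the closure of $M_p\setminus Z$. By general position, $W$ and $\partial Z$ are connected, and the maps $\pi_1(\partial Z)\to\pi_1(Z)$ and $\pi_1(W)\to\pi_1(M_p)$ are isomorphisms. So the pair $(W,\partial Z)$ is $1$-connected. By a theorem of Wall \cite{wall}, a cobordism of dimension at least $k+4$ that is $k$-connected relative to one end has a handle decomposition on that end with no handles of index at most $k$. Taking $k=1$ gives the required Morse function. For a suitable Morse--Smale gradient, its unstable manifolds are the cells of a cell structure on $M_p$ \cite{qin}.
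\end{proof}

\end{document}
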